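\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{\bf Claim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ep}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Ginzburg--Landau heat flow with many vortices]{The limit $\ep\to0$ of the Ginzburg--Landau heat flow with many vortices and measures as initial vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the parabolic Ginzburg--Landau equation with $N$ vortices, $1\ll N\ll|\log\ep|$, in the plane and in bounded domains with Dirichlet conditions. The initial energy is assumed to be minimal to leading order only, and the initial vorticity may converge to any probability measure. We prove convergence, along subsequences, to a weak solution of the Chapman--Rubinstein--Schatzman--E equation. Earlier theorems required either a regular limit and an energy excess $o(N^2)$, or $N\ll(\log\log|\log\ep|)^{1/4}$. The proof adapts an argument of Delort type used for the $\alpha$-Euler equations with vortex sheet data.
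\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the mean-field limit of the Ginzburg--Landau heat flow when the limiting density of vortices is only a measure. Let $\ep$ be the size of the vortex cores and $N$ their number. For fixed $N$ the vortices follow the gradient flow of a logarithmic interaction, see \cite{Lin,JS98,BOS}. For large $N$, Chapman, Rubinstein and Schatzman \cite{CRS} and E \cite{E} proposed a transport equation for their density, which Lin and Zhang \cite{LZ} derived from the point vortex system. Two derivations from the Ginzburg--Landau equation itself are available. Kurzke and Spirn \cite{KS} allow irregular limits, in a bounded domain with Dirichlet conditions, but they follow each vortex and need $N\ll(\log\log|\log\ep|)^{1/4}$ and very well prepared data. Serfaty \cite{Se} covers all $1\ll N\ll|\log\ep|$ in the plane, by a modulated energy method which was extended in \cite{DS}. That method needs a $C^{1,\gamma}$ limiting velocity and an initial modulated energy at most $\pi N|\log\ep|+o(N^2)$. Convergence without such regularity and preparation is stated as an open problem after Theorem 2 of \cite{Se}. We solve this problem for vorticity of distinguished sign, in the whole range $1\ll N\ll|\log\ep|$. We assume no regularity, and we allow an energy excess $o(N|\log\ep|)$.

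Our approach comes from the work of Busuioc, Iftimie, Lopes Filho and Nussenzveig Lopes \cite{BILN} on the $\alpha$-Euler equations with vortex sheet data. They split the velocity into a Biot--Savart part and a boundary part, and control the latter through the $L^1$ norm of its boundary data. They treat the former by the symmetrization of Delort and Schochet \cite{De,Sc}. Their approximate vorticities are not bounded in $H^{-1}$, and they observe that it suffices to exclude atoms after passing to the limit. We apply this scheme in the domain obtained by removing small discs around the vortices. The discs can be chosen so that the current has $L^1$ norm $O(N)$ on their boundaries, and this removes the divergent self-energy from the problem. Since we have no $H^{-1}$ bound even in the limit, we exclude atoms by means of the limit equation.

In a wider perspective, our theorems are a time-dependent counterpart of the work of Sandier and Serfaty \cite{SS03} on critical points, which also passes to the limit in the stress tensor away from small discs. It was noted in \cite{Se} that this approach did not seem to extend to the dynamics. The range of $N$ is the natural one, because for $N$ of order $|\log\ep|$ the limit equation changes, see \cite{Se}.

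We state the results at the end of this Introduction. Section \ref{s-prelim} collects identities and known tools. In Section \ref{s-vort} we locate the vortices, and in Section \ref{s-current} we recover the current from the vorticity. Section \ref{s-stress} contains the main estimate, which concerns the stress tensor at a fixed time. We pass to the limit in Section \ref{s-limit} and close with some comments.

We identify $\R^2$ with $\C$ and write $(a,b)=\re(a\bar b)$, $x^\perp=(-x_2,x_1)$ and $L=|\log\ep|$. Throughout, $\ep$ tends to zero along a sequence and the integer $N=N_\ep$ satisfies
\begin{equation}\label{range}
N\to\infty,\qquad N/L\to0 .
\end{equation}
On the time scale of the collective motion, the equation reads
\begin{equation}\label{GL}
\frac NL\,\partial_tu=\Delta u+\frac1{\ep^2}(1-|u|^2)u\qquad\text{in }\R_+\times\Omega .
\end{equation}
The potential, the energy density and the current of $u=u_\ep$ are
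\[
W=\frac{(1-|u|^2)^2}{4\ep^2},\qquad e=\frac12|\nabla u|^2+W,\qquad j=(iu,\nabla u).
\]
The normalized vorticity and energy are
\[
\om_\ep=\frac{\curl j}{2\pi N},\qquad \mu_\ep=\frac{e}{\pi NL}.
\]
The expected limit is the Chapman--Rubinstein--Schatzman--E system
\begin{equation}\label{CRSE}
\partial_t\mu=2\dive(\mu v^\perp),\qquad \curl v=2\pi\mu,\qquad \dive v=0 .
\end{equation}

To give \eqref{CRSE} a meaning for measures, set $K(x)=x^\perp/|x|^2$ and write
\[
v=v_{int}+v_{bdry},\qquad v_{int}=K*(\mu|_\Omega),
\]
so that $v_{bdry}$ is harmonic in $\Omega$. For a test function $\varphi$ let
\[
H_\varphi(x,y)=\frac{(\nabla\varphi(x)-\nabla\varphi(y))\cdot(x-y)}{|x-y|^2}\quad(x\ne y),
\qquad H_\varphi(x,x)=\tfrac12\Delta\varphi(x).
\]
We call $(\mu,v)$ a \emph{weak solution} of \eqref{CRSE} in $\Omega$, with initial data $\mu_0$, if the following conditions hold. The measures $\mu_t|_\Omega$ are non-negative, have mass at most one, depend vaguely continuously on $t\geq 0$, and have no atoms for a.e.\ $t$. The last two equations in \eqref{CRSE} hold in $\Omega$, and $v_{bdry}\in L^\infty_{loc}([0,\infty)\times\Omega)$. Finally, for all $\varphi\in C^\infty_c([0,\infty)\times\Omega)$,
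\begin{multline}\label{weak}
\int_0^\infty\!\!\int_\Omega\bigl(\partial_t\varphi-2v_{bdry}^\perp\cdot\nabla\varphi\bigr)\,d\mu_t\,dt
+\int_0^\infty\!\!\iint_{\Omega\times\Omega}H_\varphi\,d\mu_t\,d\mu_t\,dt\\
+\int_\Omega\varphi(0,\cdot)\,d\mu_0=0 .
\end{multline}

In the plane, maps of degree $N$ have infinite energy, and we renormalize as in \cite{Se}. Let $U_N$ be a smooth function equal to $(x/|x|)^N$ for $|x|\ge1$. Fix a smooth divergence free field $V$ equal to $K$ for $|x|\ge1$, and set
\[
Du=\nabla u-iNVu,\qquad e_V=\frac12|Du|^2+W,\qquad E_V(u)=\int_{\R^2}e_V .
\]
Our results are the following.

\begin{theorem}[Whole plane]\label{t-plane}
Assume \eqref{range}. Let $u_\ep$ solve \eqref{GL} in $\Omega=\R^2$, with initial data $u^0_\ep\in U_N+H^1(\R^2)$ such that
\[
|u_\ep^0|\le1,\qquad E_V(u^0_\ep)\le(1+o(1))\pi NL .
\]
Suppose that $\om_\ep(0)$ converges in $\D'(\R^2)$ to a probability measure $\mu_0$. Then there are probability measures $\mu_t$ such that, along a subsequence, $\om_\ep(t)\to\mu_t$ and $\mu_\ep(t)\to\mu_t$ in $\D'(\R^2)$ for every $t\ge0$, and $j/N\to v=K*\mu$ in $\D'((0,\infty)\times\R^2)$. The pair $(\mu,v)$ is a weak solution of \eqref{CRSE} with initial data $\mu_0$.
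\end{theorem}

\begin{theorem}[Bounded domain]\label{t-dom}
Assume \eqref{range}. Let $\Omega$ be smooth, bounded and simply connected, and let $\beta_0,\beta_1:\partial\Omega\to S^1$ be smooth maps of degrees $0$ and $1$. Let $u_\ep$ solve \eqref{GL} with $u_\ep=\beta_0\beta_1^N$ on $\partial\Omega$, and with initial data $u^0_\ep\in H^1(\Omega)$ which have this trace and satisfy
\[
|u_\ep^0|\le1,\qquad \int_\Omega e(u^0_\ep)\le(1+o(1))\pi NL .
\]
Suppose that $\om_\ep(0)\to\mu_0$ in $\D'(\Omega)$. Then there are probability measures $\mu_t$ on $\overline\Omega$ such that, along a subsequence, $\om_\ep(t)\to\mu_t$ and $\mu_\ep(t)\to\mu_t$ in $\D'(\Omega)$ for every $t\ge0$, and $j/N\to v=\nabla^\perp\psi$ in $\D'((0,\infty)\times\Omega)$. Here $\psi(t)$ solves the Neumann problem
\begin{equation}\label{neumann}
\int_\Omega\nabla\psi\cdot\nabla\chi=\int_{\partial\Omega}(i\beta_1,\partial_\tau\beta_1)\chi-2\pi\int_{\overline\Omega}\chi\,d\mu_t
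\qquad\forall\chi\in C^1(\overline\Omega).
\end{equation}
The pair $(\mu,v)$ is a weak solution of \eqref{CRSE} in $\Omega$ with initial data $\mu_0$.
\end{theorem}

Every probability measure $\mu_0$ arises from such data. For smooth compactly supported densities the usual construction gives energy $\pi NL+O(N^2)$, see \cite[Section 7.3]{SS07}, and a diagonal argument gives the general case. In particular, vortex sheets and Dirac masses are allowed.

\section{Notation and preliminary results}\label{s-prelim}

Constants $C$ and $c$ are positive and independent of $\ep$, which is always taken small. In the setting of either theorem, \eqref{GL} has a unique global solution, continuous in time for the $H^1$ distance and smooth for $t>0$; for the plane see \cite{Mi,Se}. The maximum principle gives $|u|\le1$. A sufficiently small time shift, depending on $\ep$, affects neither the hypotheses nor the conclusions. We therefore assume that $u$ is smooth up to $t=0$ and, in the plane, that $u-U_N$ is smooth in time with values in every $H^k$.

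For a function $u$ and a vector field $F$ we set
\begin{gather*}
g=\Delta u+\ep^{-2}(1-|u|^2)u,\\
S_{ab}=(\partial_au,\partial_bu)-e\,\delta_{ab},\qquad S[F]=F\otimes F-\tfrac12|F|^2I .
\end{gather*}
Direct computation gives
\begin{equation}\label{ident}
\dive j=(iu,g),\qquad \dive S=(g,\nabla u),\qquad \operatorname{tr}S=-2W .
\end{equation}
Multiply the second identity by the components of $x-a$ and integrate over $B=B(a,r)$. This gives the Pohozaev inequality
\begin{equation}\label{poho}
\Bigl|\int_BS\Bigr|\le Cr\int_{\partial B}e+Cr\int_B|g||\nabla u| .
\end{equation}
For solutions of \eqref{GL} we have $g=(N/L)\partial_tu$ and $\partial_te=\dive(\partial_tu,\nabla u)-(g,\partial_tu)$. Hence, as in \cite{JS98},
\begin{equation}\label{locen}
\frac d{dt}\int\varphi\,d\mu_\ep=\frac1{\pi N^2}\int\bigl(\nabla^2\varphi:S-\varphi|g|^2\bigr)\qquad\forall\varphi\in C^\infty_c(\Omega).
\end{equation}

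We recall two known results. The first is the growth of discs introduced by Jerrard and by Sandier, see \cite[Lemma 4.1 and Theorem 4.2]{SS07}.

\begin{lemma}\label{l-grow}
Given finitely many closed discs of total radius $r_0$, there are families $\mathcal B(s)$, $s\ge0$, of disjoint closed discs of total radius $r_0\exp s$. Their unions increase with $s$ and contain the initial discs, and each disc of $\mathcal B(s)$ contains an initial disc. For $f\ge0$ and $B\in\mathcal B(s_1)$,
\[
\int_0^{s_1}\sum_{B'\in\mathcal B(s),\,B'\subset B}r_{B'}\int_{\partial B'}f\;ds\le\int_Bf .
\]
\end{lemma}

The second is the Jacobian estimate of Jerrard and Soner \cite[Theorem 2.1]{JS02}.

\begin{lemma}\label{l-JS}
There are universal constants $C,c$ with the following property. If $\phi$ is Lipschitz on $\R^2$ with compact support $A$, and $u$ is $H^1$ near $A$, then
\[
\Bigl|\int\phi\,(i\partial_1u,\partial_2u)\Bigr|\le\frac CL\|\phi\|_{L^\infty}\int_Ae+C\ep^c\|\phi\|_{W^{1,\infty}}\Bigl(1+\int_Ae\Bigr)(1+|A|).
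\]
\end{lemma}

We also need the symmetrization of \cite{Sc} for fields which are not divergence free. We view $X\in C^\infty_c(\R^2;\R^2)$ as a complex function, with Wirtinger derivatives $\partial X$ and $\bar\partial X$, and set
\[
k_X(x,y)=\frac{X(x)-X(y)}{x-y}\quad(x\ne y),\qquad k_X(x,x)=\partial X(x).
\]
This kernel is bounded, and $\re k_{\nabla\varphi}=H_\varphi$.

\begin{lemma}\label{l-sym}
Let $F\in L^2(\R^2;\R^2)$ have compact support. Suppose that $\nu=\curl F+i\dive F$ is a finite measure without atoms. Then
\[
\int\nabla X:S[F]=\frac1{4\pi}\re\iint k_X\,d\nu\,d\nu .
\]
\end{lemma}

\begin{proof}
We have $\nabla X:S[F]=\re(\bar F^2\,\bar\partial X)$ and $\nu=2i\bar\partial\bar F$, so that
\begin{equation}\label{cauchy}
\bar F(x)=\frac1{2\pi i}\int\frac{d\nu(y)}{x-y}.
\end{equation}
If $F$ is smooth, an integration by parts gives
\[
\int\bar F^2\,\bar\partial X=\frac1{2\pi}\iint\frac{X(x)}{x-y}\,d\nu(x)\,d\nu(y),
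\]
and we symmetrize in $x$ and $y$. In general we mollify $F$. The mollified kernel converges boundedly to $k_X$ off the diagonal, and the diagonal is null for $|\nu|\otimes|\nu|$.
\end{proof}

\section{Finding the vortices from the energy}\label{s-vort}

The next lemma is a standard consequence of Lemma \ref{l-grow}, compare \cite[Chapters 4 and 6]{SS07}. We prove it in the form in which it will be used.

\begin{lemma}\label{l-vort}
Let $u$ be locally Lipschitz on $\R^2$ and smooth where $|u|<1$. Assume that $|u|\le1$, that $u-U_N\to0$ at infinity, and that $E_V(u)\le4NL$. Then there are disjoint discs $B_i$, with centers $a_i$ and total radius $L^{-10}$, and integers $d_i$ with $\sum d_i=N$, such that
\begin{equation}\label{lower}
\int_{B_i}e_V\ge(1-o(1))\pi|d_i|L
\end{equation}
and, for all $\chi\in C^1_c(\R^2)$,
\begin{equation}\label{jac}
\Bigl|\int j\cdot\nabla^\perp\chi+2\pi\sum d_i\chi(a_i)\Bigr|\le L^{-1}\|\nabla\chi\|_{L^2\cap L^\infty}.
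\end{equation}
The term $o(1)$ does not depend on $u$ or on $i$.
\end{lemma}

\begin{proof}
Since $|\nabla|u||\le|Du|$, we have $\int(1-|u|)|\nabla|u||\le C\ep L^2$. By the coarea formula, $|u|$ has a regular value $\lambda\in(1-2/L,1-1/L)$ whose level set has length at most $C\ep L^4$. The compact set $\{|u|\le\lambda\}$ is thus covered by finitely many discs of total radius at most $C\ep L^4$. We let them grow until the total radius is $L^{-10}$, which takes a time $s_1\ge(1-o(1))L$. Let $B_i$ be the final discs and $d_i$ the degree of $u$ on $\partial B_i$. These degrees add up to $N$.

Consider a circle $\partial B'$ of radius $r$ and degree $d\ne0$ met during the growth. Writing locally $u=|u|\exp(i\theta)$, we have $|Du|\ge\lambda|\nabla\theta-NV|$ on this circle. The circulation of $\nabla\theta-NV$ is $2\pi d+O(Nr^2)$. The Cauchy--Schwarz inequality gives $r\int_{\partial B'}e_V\ge(1-o(1))\pi|d|$. At each stage the degrees of the discs contained in $B_i$ add up to $d_i$, so \eqref{lower} follows from Lemma \ref{l-grow}.

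Next let $\tilde\jmath=\Theta(|u|^2)j$, where $\Theta$ is smooth and $\Theta(s)=1/s$ for $s\ge1/4$. Then $\curl\tilde\jmath$ is supported in $\{|u|\le1/2\}$, is bounded by $C|\nabla u|^2$, and has integral $2\pi d_i$ over $B_i$. Therefore
\[
\Bigl|\int\chi\curl\tilde\jmath-2\pi\sum d_i\chi(a_i)\Bigr|\le CL^{-8}\|\nabla\chi\|_{L^\infty}.
\]
Moreover $|\tilde\jmath-j|\le C(1-|u|^2)(|Du|+N)$, whose norm in $L^1+L^2$ is at most $C\ep L^2$. This proves \eqref{jac}.
\end{proof}

In particular $E_V(u)\ge(1-o(1))\pi NL$. If also $E_V(u)\le(1+o(1))\pi NL$, then \eqref{lower} and $\sum d_i=N$ imply that $\sum|d_i|=(1+o(1))N$ and
\begin{equation}\label{sat}
\sum_i\Bigl|\int_{B_i}e_V-\pi Ld_i\Bigr|+\int_{\R^2\setminus\bigcup B_i}e_V=o(NL).
\end{equation}
On bounded sets, the $L^1$ norm of $e-e_V$ is $O(N\sqrt{NL})=o(NL)$. In this case we thus have
\begin{equation}\label{same}
\mu_\ep-\frac1N\sum d_i\delta_{a_i}\to0,\qquad \om_\ep-\frac1N\sum d_i\delta_{a_i}\to0\qquad\text{in }\D'(\R^2).
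\end{equation}

\section{Finding the current from the vorticity}\label{s-current}

In this section we derive the a priori information needed in both theorems. Fix $T>0$ and an open set $G\Subset\Omega$, and define
\[
m_\ep(t)=\sup\Bigl\{\frac1N\int j(t)\cdot F\ ;\ F\in C_c^\infty(G;\R^2),\ \|F\|_{C^1}\le1\Bigr\}.
\]

\begin{proposition}\label{p-apriori}
Under the hypotheses of Theorem \ref{t-plane} or Theorem \ref{t-dom}, the following statements hold.
\begin{enumerate}
\item[a)] $\int_0^T\!\int_\Omega|g|^2=o(N^2)$ and $\sup_{t\le T}\mu_\ep(t)(G)\le1+o(1)$.
\item[b)] $\mu_\ep(t)-\om_\ep(t)\to0$ in $\D'(\Omega)$ for every $t\le T$.
\item[c)] $m_\ep\le C+m_\ep'$, where $m_\ep'\to0$ in $L^2(0,T)$.
\item[d)] If $\mu_\ep(t)\,dt\to\mu_t\,dt$ vaguely on $[0,T]\times\overline\Omega$, then $j/N$ converges in $\D'((0,T)\times\Omega)$ to the field $v$ described in the theorem.
\end{enumerate}
\end{proposition}

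\begin{proof}[Proof in a bounded domain]
Extend $\beta_0$ and $\beta_1$ to smooth $S^1$-valued maps on $\R^2\setminus\Omega$, equal to $1$ and to $x/|x|$ for large $|x|$. Extend $u$ by $\beta_0\beta_1^N$. Then $E_V(u)=\int_\Omega e+o(NL)$. The energy identity
\[
\int_\Omega e(t)+\frac LN\int_0^t\!\!\int_\Omega|g|^2=\int_\Omega e(0)
\]
and Section \ref{s-vort} give a) and b), as well as \eqref{same} uniformly in $t$.

Write $F\in C_c^\infty(G;\R^2)$ as $F=\nabla^\perp\chi+\nabla p$ in $\Omega$, with $p=0$ on $\partial\Omega$. Then $\Delta\chi=\curl F$ and $\partial_n\chi=0$. By elliptic regularity we may normalize and extend $\chi$ so that it has support in a fixed disc and $\|\chi\|_{C^1}\le C\|F\|_{C^1}$. We use \eqref{ident}, \eqref{jac} and the fact that $\curl j=0$ outside $\Omega$ to find
\[
\int_\Omega j\cdot F=N\int_{\partial\Omega}(i\beta_1,\partial_\tau\beta_1)\chi-2\pi\sum d_i\chi(a_i)+O\bigl((1+\|g\|_{L^2(\Omega)})\|F\|_{C^1}\bigr).
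\]
This gives c). It also gives d), because $\int_\Omega\nabla^\perp\psi\cdot F=\int_\Omega\nabla\psi\cdot\nabla\chi$.
\end{proof}

In the plane there are two additional difficulties: $E_V$ is not monotone, and a large-scale phase gradient could carry the vortices along. Both are handled by an estimate for the flux of vorticity.

\begin{lemma}\label{l-flux}
Let $\Omega=\R^2$, $t_1\le T$ and $1/L\le\sigma\le2$. Suppose that $E_V\le4NL$ on $[0,t_1]$ and $\int_0^{t_1}\|\partial_tu\|_{L^2}^2\le\sigma^2L^2$. Let $Z(t,x)$ be a vector field with $|Z|\le(1+|x|)^{-1}$ and Lipschitz constant at most $L^3$. Then
\[
\Bigl|\int_0^{t_1}\!\!\int Z\cdot(i\nabla u,\partial_tu)\Bigr|\le C\sigma\sqrt{NL}+o(1).
\]
\end{lemma}

\begin{proof}
The $L^2$ norm of $|Z||\nabla u|$ at a fixed time is at most $CL$ on $\R^2$ and at most $CL^{-2}$ on $\{|x|>L^3\}$. Hence the region $|x|>L^3$, and the times within $2L^{-6}$ of $0$ or $t_1$, contribute $O(1/L)$. We may thus assume that $Z$ has compact support in $(0,t_1)\times B(0,2L^3)$, with Lipschitz constant at most $CL^6$. A partition of unity splits $Z$ into $O(L^6)$ pieces supported over squares of side $2$ with bounded overlap.

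Let $\delta=\sigma^{-1}\sqrt{N/L}$, so that $1/L\le\delta\le L$. For the first component of each piece we freeze $x_2$, apply Lemma \ref{l-JS} to the map $(x_1,s)\mapsto u(\delta s,x_1,x_2)$, and integrate in $x_2$. We treat the second component in the same way. Summing over the pieces bounds the integral by
\[
\frac CL\int_0^{t_1}\!\!\int\frac{\delta^{-1}e+\delta|\partial_tu|^2}{1+|x|}+\ep^cL^C .
\]
Since $e\le2e_V+N^2|V|^2$, we have $\int e/(1+|x|)\le CNL$. The first term is therefore at most $C(\delta^{-1}N+\delta\sigma^2L)\le C\sigma\sqrt{NL}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p-apriori} in the plane]
Let
\[
\Gamma(t)=E_V(u(t))+\frac NL\int_0^t\|\partial_tu\|_{L^2}^2 .
\]
Since $D\cdot Du=\Delta u-2iNV\cdot\nabla u-N^2|V|^2u$, equation \eqref{GL} gives
\[
\Gamma'=2N\int V\cdot(i\nabla u,\partial_tu)+\frac{N^2}2\frac d{dt}\int|V|^2(|u|^2-1).
\]
As long as $\Gamma\le4NL$ and $t\le T$, Lemma \ref{l-flux} with $\sigma=2$ yields
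\[
\Gamma(t)\le\Gamma(0)+CN\sqrt{NL}+C\ep L^3\le(1+o(1))\pi NL .
\]
By continuity this holds on all of $[0,T]$. Section \ref{s-vort} now gives a) and b), as well as \eqref{sat} and \eqref{same} uniformly in $t$. From here on we may use Lemma \ref{l-flux} with $t_1=T$ and some $\sigma\to0$.

Let $w=j-NV$, let $\kappa=L/N$, and let $\Q$ be the orthogonal projector onto gradients in $L^2(\R^2;\R^2)$. We have $|w|\le|Du|+CN(1-|u|^2)$, hence $\|w\|_{L^2}\le CL$. By \eqref{ident},
\[
\partial_tw=\kappa\nabla\dive w-2(i\nabla u,\partial_tu).
\]
Fix $F\in C_c^\infty(\R^2;\R^2)$ and set $y(t)=\int w\cdot\Q F$. We show that $\|y\|_{L^2(0,T)}=o(N)$. We may assume that this norm is at least one. Put $y_1=y/\|y\|_{L^2(0,T)}$, so that $|y_1|\le CL$, and
\[
Z(t)=\int_t^Ty_1(s)\exp(\kappa(s-t)\Delta)\Q F\,ds .
\]
This field is a gradient and solves $\partial_tZ+\kappa\Delta Z=-y_1\Q F$. Therefore
\begin{equation}\label{dual}
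\|y\|_{L^2(0,T)}=\int w(0)\cdot Z(0)-2\int_0^T\!\!\int Z\cdot(i\nabla u,\partial_tu).
\end{equation}
The usual bound for the Oseen kernel gives $|\exp(s\Delta)\Q F|\le C(1+s+|x|^2)^{-1}$. By the Cauchy--Schwarz inequality,
\[
|Z|\le C\kappa^{-1/2}(1+|x|)^{-1}.
\]
The Lipschitz constant of $Z$ is at most $CL$. By Lemma \ref{l-flux}, the last term in \eqref{dual} is at most $C\sigma N+o(1)=o(N)$.

The Fourier transform of $Z(0)$ is bounded by $C|\int_0^Ty_1(s)\exp(-\kappa s|\xi|^2)ds|$. The Laplace transform is bounded on $L^2(0,\infty)$, so $\|Z(0)\|_{L^2}\le C\kappa^{-1/2}$. By \eqref{sat}, the $L^2$ norm of $w(0)$ outside the discs $B_i$ is $o(\sqrt{NL})$. Its $L^1$ norm inside them is $o(1)$. The first term on the right of \eqref{dual} is thus $o(N)$ as well.

We also have $\|\nabla\Q w\|_{L^2}=\|\dive j\|_{L^2}\le\|g\|_{L^2}$. The Poincar\'e inequality and the estimate for $y$, with two choices of $F$, imply that
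\[
\|\Q w\|_{L^2((0,T)\times G)}=o(N).
\]
Finally, write $F\in C^\infty_c(G;\R^2)$ as $F=\nabla^\perp\chi+\Q F$, with
\[
(1+|x|)|\chi|+(1+|x|)^2|\nabla\chi|\le C\|F\|_{C^1}.
\]
Inequality \eqref{jac} extends to such $\chi$ by truncation, and $\int V\cdot\Q F=0$. Hence
\[
\int j\cdot F=-2\pi\sum d_i\chi(a_i)+\int\Q w\cdot F+O(L^{-1}\|F\|_{C^1}).
\]
This gives c). Since $\chi$ vanishes at infinity and $-2\pi\int\chi\,d\mu_t=\int(K*\mu_t)\cdot F$, it also gives d).
\end{proof}

\section{Stress tensor estimates}\label{s-stress}

The tensor $S$ has $L^1$ norm of order $NL$, whereas \eqref{locen} requires its value up to $o(N^2)$. We obtain this precision here, at a fixed time.

Fix $\zeta\in C_c^\infty(G;[0,1])$ and a compact neighborhood $G'\subset G$ of $\supp\zeta$. Let $O$ be the interior of $\{\zeta=1\}$. In this section $u$ is any smooth function on $G$ with
\[
|u|\le1,\qquad\int_Ge\le4NL .
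\]
We write
\[
\gamma=\|g\|_{L^2(G)},\qquad\varrho=\sqrt\ep,\qquad\Sigma=\{x\in G'\ ;\ |u(x)|\le1/2\}.
\]
We first choose the discs to be removed. The first assertion below is proved by an argument of Struwe \cite{St}.

\begin{lemma}\label{l-discs}
Suppose that $\gamma\le L$. There is a universal $\eta>0$ such that $\int_{B(x,\varrho)}e\ge\eta L$ for all $x\in\Sigma$. Moreover, the $3\varrho$-neighborhood of $\Sigma$ is covered by disjoint closed discs $D_i\subset G$, of radii $r_i$, such that
\begin{equation}\label{discs}
\sum r_i\le\ep^{1/3},\qquad\int_{D_i}e\ge\eta L,\qquad\sum r_i\int_{\partial D_i}e\le32N .
\end{equation}
\end{lemma}

\begin{proof}
Let $x\in\Sigma$. The function $u(x+\ep\,\cdot)$ is bounded by one, and the norm of its Laplacian in $L^2(B(0,2))$ is at most $C+\ep\gamma$. It is therefore bounded in $C^{1/2}(B(0,1))$, and $\int_{B(x,\ep)}W\ge c$. Taking the trace in \eqref{poho}, we get
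\[
c\le Cr\int_{\partial B(x,r)}e+C\varrho L^2\qquad\text{for }\ep<r<\varrho .
\]
Integration against $dr/r$ proves the first assertion.

Choose a maximal family of points $x_k\in\Sigma$ at mutual distances at least $2\varrho$. The open discs $B(x_k,\varrho)$ are disjoint, so there are at most $4N/\eta$ of them. Apply Lemma \ref{l-grow} to the closed discs of centers $x_k$ and radius $5\varrho$, for $0\le s\le L/8$. The first two inequalities in \eqref{discs} hold for every such $s$. The third holds for some $s$, because the integral in $s$ of its left-hand side is at most $4NL$.
\end{proof}

Outside these discs the modulus of $u$ plays no role.

\begin{lemma}\label{l-out}
Suppose that $\gamma\le L$, and let $A=\supp\zeta\setminus\bigcup D_i$. Then, uniformly in $u$,
\[
\int_A\bigl(|S-S[j]|+|\curl j|\bigr)=o(1).
\]
\end{lemma}

\begin{proof}
Let $x\in A$. On $B(x,3\varrho)$ we can write $u=f\exp(i\theta)$ with $1/2\le f\le1$, and
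\[
\dive(f^2\nabla\theta)=(iu,g),\qquad
\Delta f-f|\nabla\theta|^2+\ep^{-2}f(1-f^2)=(u/f,g).
\]
Set $I_x=\int_{B(x,3\varrho)}(e+\varrho^2|g|^2)$. Meyers' estimate \cite{Me} for the first equation provides a universal $p\in(2,4]$ such that
\[
\|\nabla\theta\|^2_{L^p(B(x,2\varrho))}\le C\varrho^{-2/q}I_x,\qquad\text{where }1/q=1-2/p .
\]
Since $q\ge2$, we have $\|1-f\|_{L^q}\le\|1-f\|_{L^2}^{2/q}\le(C\ep L)^{2/q}$. H\"older's inequality gives
\[
\int_{B(x,2\varrho)}(1-f)|\nabla\theta|^2\le C(\ep L/\varrho)^{2/q}I_x .
\]
Now multiply the second equation by $\xi^2(1-f)$, where $\xi$ is a standard cutoff between $B(x,\varrho)$ and $B(x,2\varrho)$. The terms containing $\nabla\xi$ or $g$ are bounded by $C(\ep/\varrho)I_x$. We obtain
\[
\int_{B(x,\varrho)}\bigl(|\nabla f|^2+W+(1-f)|\nabla\theta|^2\bigr)\le C\ep^cI_x .
\]
Cover $A$ by such discs in such a way that the tripled discs have bounded overlap. The same integral over $A$ is then at most $C\ep^cL^2$. The integrand controls $|S-S[j]|$, because $j=f^2\nabla\theta$. Finally $|\curl j|\le C|\nabla f||\nabla u|$, and we use the Cauchy--Schwarz inequality.
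\end{proof}

To state the main result of the section we define, for $x\in O$,
\[
h_\ep(x)=\frac1N\int\frac{(\nabla^\perp\zeta\cdot j+i\nabla\zeta\cdot j)(y)}{x-y}\,dy .
\]
This function describes the influence on $O$ of everything outside it. For $X\in C_c^\infty(O;\R^2)$ we have $\|Xh_\ep\|_{C^1}\le C_Xm_\ep$. Given a non-negative measure $\mu$, we let $a(X,\mu)$ be the supremum of $\mu(\{x\})$ over $x\in\supp\bar\partial X$.

\begin{proposition}\label{p-stress}
Let $X\in C_c^\infty(O;\R^2)$.
\begin{enumerate}
\item[a)] We have $|\int\nabla X:S|\le C_X(N^2+\gamma^2+N^2m_\ep^2)$.
\item[b)] Suppose that $\gamma=o(N)$, that $m_\ep$ is bounded, and that $\mu_\ep$ and $\om_\ep$ both converge to $\mu$ in $\D'(G)$. Then
\begin{multline*}
\limsup_{\ep\to0}\Bigl|\frac1{N^2}\int\nabla X:S-\pi\re\iint k_X\,d(\zeta\mu)\,d(\zeta\mu)-\re\int Xh_\ep\,d\mu\Bigr|\\
\le C\|\nabla X\|_{L^\infty}\,a(X,\mu)^{1/2},
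\end{multline*}
where $C$ is universal.
\end{enumerate}
\end{proposition}

\begin{proof}
If $\gamma>L$, then a) follows from $\int_G|S|\le CNL$. We assume from now on that $\gamma\le L$.

On each $D_i$ we replace $\nabla X$ by its value at the center and use \eqref{poho}. By \eqref{discs},
\[
\sum_i\Bigl|\int_{D_i}\nabla X:S\Bigr|\le C_X(N+\ep^{1/3}L^2).
\]
Let $F=\zeta j\mathbf 1_A$. By Lemma \ref{l-out},
\begin{equation}\label{reduce}
\int\nabla X:S=\int\nabla X:S[F]+O(N).
\end{equation}
We split $\curl F+i\dive F=\nu_1+\nu_2$, where $\nu_2=(\nabla^\perp\zeta\cdot j+i\nabla\zeta\cdot j)\mathbf 1_A$ vanishes in $O$. The measure $\nu_1$ consists of a layer on the circles $\partial D_i$, with density at most $|j|$, and of the function $\zeta(\curl j+i\dive j)\mathbf 1_A$. This function has $L^1$ norm at most $C_G\gamma+o(1)$. For the layer we use
\[
\int_{\partial D_i}|j|\le\Bigl(4\pi r_i\int_{\partial D_i}e\Bigr)^{1/2}.
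\]
Let $E$ be a Borel set, and let $E_\ep$ be the part of its $2\ep^{1/3}$-neighborhood lying in $G$. By \eqref{discs}, at most $\pi N\mu_\ep(E_\ep)/\eta$ of the discs meet $E$. The Cauchy--Schwarz inequality and the last bound in \eqref{discs} give
\begin{equation}\label{key}
|\nu_1|(E)\le CN\mu_\ep(E_\ep)^{1/2}+C_G\gamma+o(1),
\end{equation}
uniformly in $E$ and with $C$ universal.

We now apply Lemma \ref{l-sym}. The kernel $k_X$ vanishes on $\supp\nu_2\times\supp\nu_2$. The $L^1$ norm of $j$ on $\bigcup D_i$ is at most $C\ep^{1/3}L$, so the factor $\mathbf 1_A$ in $\nu_2$ can be dropped at a cost $o(1)$. Thus \eqref{reduce} becomes
\begin{equation}\label{repr}
\int\nabla X:S=\frac1{4\pi}\re\iint k_X\,d\nu_1\,d\nu_1+\frac N{2\pi}\re\int Xh_\ep\,d\nu_1+O(N).
\end{equation}
Part a) follows from \eqref{repr} and from \eqref{key} with $E=G$.

Under the hypotheses of b), $\nu_1-\zeta(\curl j+i\dive j)\to0$ in $\D'$ and $\dive j=o(N)$ in $L^2(G)$. Since $\nu_1/N$ is bounded in total variation, it converges weakly to $2\pi\zeta\mu$. The functions $Xh_\ep$ are bounded in $C^1$. Hence the second term in \eqref{repr}, divided by $N^2$, equals $\re\int Xh_\ep\,d\mu+o(1)$.

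For the first term, let $\xi_\delta(x,y)$ be a continuous cutoff equal to one for $|x-y|\le\delta/2$ and to zero for $|x-y|\ge\delta$. The kernel
\[
k^\delta=(1-\xi_\delta)k_X+\xi_\delta\,\partial X(x)
\]
is continuous, so
\[
N^{-2}\iint k^\delta\,d\nu_1\,d\nu_1\to4\pi^2\iint k^\delta\,d(\zeta\mu)\,d(\zeta\mu).
\]
As $\delta\to0$, $k^\delta$ converges boundedly to $k_X$ at every point, including the diagonal. Taylor's formula gives
\[
|k_X-k^\delta|\le\mathbf 1_{|x-y|\le\delta}\bigl(|\bar\partial X(x)|+C_X\delta\bigr).
\]
We use \eqref{key} with $E=\overline{B(x,\delta)}$ and with $E=G$ to obtain
\begin{multline*}
\limsup_{\ep\to0}\frac1{N^2}\iint|k_X-k^\delta|\,d|\nu_1|\,d|\nu_1|\\
\le C_X\delta+C\|\nabla X\|_{L^\infty}\sup_{x\in\supp\bar\partial X}\mu(B(x,2\delta))^{1/2}.
\end{multline*}
By compactness, the supremum tends to $a(X,\mu)^{1/2}$ as $\delta\to0$. This proves b).
\end{proof}

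\section{Passing to the limit $\ep\to0$}\label{s-limit}

We first obtain the limit equation up to an error carried by the atoms of $\mu$. We then use that equation to show that there are no atoms.

\begin{proof}[Proof of Theorems \ref{t-plane} and \ref{t-dom}]
By a diagonal argument it suffices to work with fixed $T$, $G$ and $\zeta$, where the sets $O$ exhaust $\Omega$. Let $\varphi\in C_c^\infty(O)$. By Propositions \ref{p-apriori} and \ref{p-stress} a), the right-hand side of \eqref{locen} is bounded by a constant plus a function tending to zero in $L^1(0,T)$. It is therefore equi-integrable.

By the Ascoli theorem we can extract a subsequence such that, for every $t$, $\mu_\ep(t)\to\mu_t$ vaguely in $\Omega$. The limit is vaguely continuous in $t$ and has mass at most one. By Proposition \ref{p-apriori} b), $\om_\ep(t)$ has the same limit, so the value at $t=0$ is the given $\mu_0$. In a bounded domain we also assume that $\mu_\ep(t)\,dt$ converges on $[0,T]\times\overline\Omega$. Since $\mu_\ep(t)(\Omega)\to1$, this extends $\mu_t$ to a probability measure on $\overline\Omega$ for a.e.\ $t$; at the other times the extension is immaterial.

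Proposition \ref{p-apriori} d) gives $j/N\to v$. By part c), the convergence is weak in $L^2(0,T;H^{-3}(G))$ and $v\in L^\infty(0,T;H^{-3}(G))$. Hence the harmonic field $v_{bdry}$ is locally bounded. After a further extraction, $\gamma(t)=o(N)$ and $m_\ep(t)$ is bounded, for a.e.\ $t$. At these times Proposition \ref{p-stress} b) applies with $X=\nabla\varphi$.

The expression $\re\int Xh_\ep\,d\mu_t$ is the pairing of $j/N$ with a smooth field which depends continuously on $t$. Its time integrals therefore converge to those of $\re\int Xh\,d\mu_t$, where $h$ is defined like $h_\ep$ with $v$ in place of $j/N$. Formula \eqref{cauchy}, applied to $\zeta v$, shows that in $O$
\[
h=2\pi i\,\overline{v_\zeta},\qquad\text{where }v_\zeta=v-K*(\zeta\mu).
\]
Thus $\re(Xh)=-2\pi v_\zeta^\perp\cdot X$. Note that $v_\zeta$ is locally bounded on $[0,T]\times O$. We set
\[
R_\varphi(t)=\iint H_\varphi\,d(\zeta\mu_t)\,d(\zeta\mu_t)-2\int v_\zeta^\perp\cdot\nabla\varphi\,d\mu_t .
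\]
We integrate \eqref{locen} in time and apply Fatou's lemma to the error, as equi-integrability permits. For all $\varphi\in C_c^\infty(O)$ and $0\le t_0<t_1\le T$ we obtain
\begin{equation}\label{defect}
\Bigl|\int\varphi\,d(\mu_{t_1}-\mu_{t_0})-\int_{t_0}^{t_1}R_\varphi\,dt\Bigr|
\le C\|\nabla^2\varphi\|_{L^\infty}\int_{t_0}^{t_1}a(\nabla\varphi,\mu_t)^{1/2}\,dt .
\end{equation}

The right-hand side is a diagonal defect in the sense of Poupaud \cite{Po}. It does not see an atom near which $\nabla\varphi$ is holomorphic, for instance when $\varphi$ is linear or equal to $|x|^2$ there. This lets us use localized moments, a device familiar from chemotaxis \cite{SeSu}.

\begin{claim}\label{c-atoms}
For a.e.\ $t\in(0,T)$, the measure $\mu_t$ has no atoms in $O$.
\end{claim}

\begin{proof}[Proof of Claim]
For a closed disc $D\subset O$ with rational center and radius, let $M_D(t)=\max_{x\in D}\mu_t(\{x\})$. Both $M_D(t)$ and $\mu_t(D)$ are upper semicontinuous in $t$. Almost every $t_0$ is a Lebesgue point of all the functions $M_D$. Suppose that at such a time $\mu_{t_0}$ has an atom of mass $m>0$ at $x_0\in O$. We translate so that $t_0=0$ and $x_0=0$.

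We will use test functions $\varphi=\Phi(x/r)$, with $\Phi\in C_c^\infty(B(0,2))$ and $r\to0$. For these, $|R_\varphi|$ and the integrand of the error in \eqref{defect} are $O(r^{-2})$. Take first $0\le\Phi\le1$, supported in $B(0,1/2)$, with $\Phi(0)=1$. We find $c_0\in(0,1)$, independent of $r$, such that
\begin{equation}\label{stay}
\mu_t(B(0,r/2))\ge m/2\qquad\text{for }0\le t\le c_0r^2 .
\end{equation}

Let $0<\delta<m/4$, and choose $D$ with the origin in its interior and $\mu_0(D)<m+\delta$. For small $r$ we have $B(0,2r)\subset D$ and $\mu_t(D)<m+\delta$ on $[0,c_0r^2]$. Call a time in this interval good if $M_D(t)>m-\delta$. The other times form a set of measure $o(r^2)$. At a good time, $\mu_t|_D$ is the sum of an atom at a point $x(t)$, whose mass is within $\delta$ of $m$, and a remainder of mass less than $2\delta$. By \eqref{stay}, $|x(t)|<r/2$.

Now let $\Phi$ coincide on $B(0,1)$ with $x_1$, $x_2$ or $|x|^2$. Then $\bar\partial\nabla\varphi$ is supported in $\{r\le|x|\le2r\}$, so $a(\nabla\varphi,\mu_t)\le2\delta$ at good times. At these times $R_\varphi$ has three contributions. The main atom paired with itself gives $(\frac12m^2\Delta\Phi(0)+O(\delta))r^{-2}$. The other pairs in $D\times D$ give $O(\delta r^{-2})$. The pairs with a point outside $D$, and the term with $v_\zeta$, are bounded by $C_D/r$.

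At time zero and at good times, $\int\varphi\,d\mu_t=m\Phi(x(t)/r)+O(\delta)$, with $x(0)=0$. Choose a good time $t\in[c_0r^2/2,c_0r^2]$ and put $z=x(t)/r$. Inequality \eqref{defect} gives
\[
m\Phi(z)=\frac{m^2t}{2r^2}\Delta\Phi(0)+O(\sqrt\delta)+o(1)\qquad\text{as }r\to0,
\]
where the constant in $O(\sqrt\delta)$ does not depend on $\delta$, $D$ or $r$. The two linear choices of $\Phi$ give $m|z|\le C\sqrt\delta+o(1)$. The quadratic choice gives $m|z|^2\ge m^2c_0-C\sqrt\delta-o(1)$. These inequalities are incompatible if $\delta$, and then $r$, are small enough.
\end{proof}

By Claim \ref{c-atoms}, the right-hand side of \eqref{defect} is zero. Since $\zeta=1$ near $\supp\varphi$ and $v_\zeta=v_{bdry}+K*((1-\zeta)\mu|_\Omega)$, we have
\[
R_\varphi(t)=\iint_{\Omega\times\Omega}H_\varphi\,d\mu_t\,d\mu_t-2\int_\Omega v_{bdry}^\perp\cdot\nabla\varphi\,d\mu_t .
\]
This proves \eqref{weak} for products of a function of $t$ and a function of $x$, and then for all test functions by density.

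It remains to check that no mass is lost in the plane. There $v_{bdry}=0$, and a cutoff $\varphi=\Phi(x/r)$ satisfies $|H_\varphi|\le Cr^{-2}$. Letting $r\to\infty$ gives $\mu_t(\R^2)=\mu_0(\R^2)=1$. The proof of both theorems is complete.
\end{proof}

\section{Comments and conclusions}

We have derived the Chapman--Rubinstein--Schatzman--E equation from the Ginzburg--Landau heat flow for all $1\ll N\ll|\log\ep|$, with no regularity of the vorticity and with an energy hypothesis at leading order only. We add three remarks.

First, subsequences cannot be avoided, and the limit need not be the solution which becomes bounded at once, studied in \cite{SV}. Let $\mu_0$ be the uniform probability measure on the unit circle. Take for $u^0_\ep$ the product of $N$ standard vortices at the $N$-th roots of unity, so that the solution is invariant under rotation by $2\pi/N$. Fix a compact annulus around the origin and a time at which $\gamma\le L$. By Lemma \ref{l-discs}, each point of the annulus where $|u|\le1/2$ gives $N$ disjoint discs of radius $\varrho$, each with energy at least $\eta L$. All such points therefore lie within $2\varrho$ of a bounded number of circles, and $\mu_t$ is singular for a.e.\ $t$. On the other hand, smooth solutions of \eqref{CRSE} satisfy $\dot\mu=-4\pi\mu^2$ along characteristics, so $\mu_t\le1/(4\pi t)$. Applying \cite[Theorem 2]{Se} to smooth radial approximations of $\mu_0$ and taking a diagonal sequence, we obtain admissible data with the same $\mu_0$ whose limits obey this bound.

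Second, as in \cite{BILN}, the test functions in Theorem \ref{t-dom} vanish near the boundary. Vorticity which reaches $\partial\Omega$ keeps acting on the interior through \eqref{neumann}, but we do not describe its motion there. We also do not treat Neumann conditions for $u$, under which vortices leave the domain and release their energy.

Third, the energy hypothesis forces all but $o(N)$ of the vortices to be positive. The part of the question in \cite{Se} which concerns vorticity of both signs remains open. Formula \eqref{repr} uses no sign condition, but in that case the limits of the energy and of the vorticity differ, and \eqref{locen} no longer gives a closed equation.

\begin{thebibliography}{99}
\small
\bibitem{BOS} F. Bethuel, G. Orlandi and D. Smets, Collisions and phase-vortex interactions in dissipative Ginzburg--Landau dynamics, Duke Math. J. 130 (2005), 523--614.
\bibitem{BILN} A. V. Busuioc, D. Iftimie, M. C. Lopes Filho and H. J. Nussenzveig Lopes, The limit $\alpha\to0$ of the $\alpha$-Euler equations in the half-plane with no-slip boundary conditions and vortex sheet initial data, SIAM J. Math. Anal. 52 (2020).
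\bibitem{CRS} S. J. Chapman, J. Rubinstein and M. Schatzman, A mean-field model of superconducting vortices, European J. Appl. Math. 7 (1996), 97--111.
\bibitem{De} J.-M. Delort, Existence de nappes de tourbillon en dimension deux, J. Amer. Math. Soc. 4 (1991), 553--586.
\bibitem{DS} M. Duerinckx and S. Serfaty, Mean-field dynamics for Ginzburg--Landau vortices with pinning and forcing, Ann. PDE 4 (2018), Paper 19.
\bibitem{E} W. E, Dynamics of vortex liquids in Ginzburg--Landau theories with applications to superconductivity, Phys. Rev. B 50 (1994), 1126--1135.
\bibitem{JS98} R. L. Jerrard and H. M. Soner, Dynamics of Ginzburg--Landau vortices, Arch. Rational Mech. Anal. 142 (1998), 99--125.
\bibitem{JS02} R. L. Jerrard and H. M. Soner, The Jacobian and the Ginzburg--Landau energy, Calc. Var. Partial Differential Equations 14 (2002), 151--191.
\bibitem{KS} M. Kurzke and D. Spirn, Vortex liquids and the Ginzburg--Landau equation, Forum Math. Sigma 2 (2014), e11.
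\bibitem{Lin} F.-H. Lin, Some dynamical properties of Ginzburg--Landau vortices, Comm. Pure Appl. Math. 49 (1996), 323--359.
\bibitem{LZ} F.-H. Lin and P. Zhang, On the hydrodynamic limit of Ginzburg--Landau vortices, Discrete Contin. Dynam. Systems 6 (2000), 121--142.
\bibitem{Me} N. G. Meyers, An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations, Ann. Scuola Norm. Sup. Pisa 17 (1963), 189--206.
\bibitem{Mi} E. Miot, Dynamics of vortices for the complex Ginzburg--Landau equation, Anal. PDE 2 (2009), 159--186.
\bibitem{Po} F. Poupaud, Diagonal defect measures, adhesion dynamics and Euler equation, Methods Appl. Anal. 9 (2002), 533--561.
\bibitem{SS03} E. Sandier and S. Serfaty, Limiting vorticities for the Ginzburg--Landau equations, Duke Math. J. 117 (2003), 403--446.
\bibitem{SS07} E. Sandier and S. Serfaty, \emph{Vortices in the Magnetic Ginzburg--Landau Model}, Birkh\"auser, Boston, 2007.
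\bibitem{Sc} S. Schochet, The weak vorticity formulation of the 2-D Euler equations and concentration-cancellation, Comm. Partial Differential Equations 20 (1995), 1077--1104.
\bibitem{SeSu} T. Senba and T. Suzuki, Weak solutions to a parabolic-elliptic system of chemotaxis, J. Funct. Anal. 191 (2002), 17--51.
\bibitem{Se} S. Serfaty, Mean field limits of the Gross--Pitaevskii and parabolic Ginzburg--Landau equations, J. Amer. Math. Soc. 30 (2017), 713--768.
\bibitem{SV} S. Serfaty and J. L. V\'azquez, A mean field equation as limit of nonlinear diffusions with fractional Laplacian operators, Calc. Var. Partial Differential Equations 49 (2014), 1091--1120.
\bibitem{St} M. Struwe, On the asymptotic behavior of minimizers of the Ginzburg--Landau model in 2 dimensions, Differential Integral Equations 7 (1994), 1613--1624.
\end{thebibliography}

\end{document}
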